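\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qed}{\hspace*{\fill}q.e.d.\medskip}
\begin{document}

\begin{center}
{\bf\Large Ends, index and stability of\\ minimal hypersurfaces in $\R^{n+1}$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For $n\geq3$, we prove that a complete minimal hypersurface $M$ in $\R^{n+1}$ has at most $1+c(n)\Ind(M)$ ends, with $c(n)$ explicit. Neither finite total curvature, embeddedness nor orientability is assumed. The stable orientable case is the theorem of Cao-Shen-Zhu. For $n\geq4$, we also show that a complete $\frac{n-2}{n}$-stable minimal hypersurface has one end or is a catenoid. This is the optimal stability constant, and it answers a question of Cheng and Zhou.
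\end{abstract}

\section{Introduction}

We study how the second variation of volume limits the number of ends of a complete minimal hypersurface $M^n$ in $\R^{n+1}$. All submanifolds are connected, immersed and without boundary. The index $\Ind(M)$ is the supremum of the dimensions of spaces of compactly supported normal variations on which the second variation is negative definite, and $M$ is stable if $\Ind(M)=0$. A complete two-sided stable $M$ is a hyperplane when $n\leq6$, by \cite{DP,FS} for $n=2$ and by \cite{CL}, \cite{CLMS}, \cite{M} and the recent preprint \cite{HLW} for $n=3,4,5,6$. This fails for $n\geq7$ (see \cite{BDG}). In every dimension $n\geq3$, however, Cao-Shen-Zhu \cite{CSZ} proved that such an $M$ has only one end. Li-Wang \cite{LW1} then showed that a two-sided $M$ of finite index has finitely many ends. Their bound depends on the geometry of a compact part of $M$.

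The bounds by the index alone that we know of all assume finite total curvature, $\int_M|A|^n<\infty$. Let $k$ be the number of ends. Under this assumption C. Li \cite{Li} bounded $b_1(M)+k-1$ by $\binom{n+1}{2}$ times the sum of the index and the nullity, and removed the nullity under a condition on the principal curvatures. For non-flat embedded $M$ of finite total curvature, Chodosh-Gianocca \cite{CG} proved that index one characterizes the catenoid, and J. Li \cite{JL} obtained
\begin{equation}\label{JL}
b_1(M)+k-2\leq\binom{n+1}{2}\,(\Ind(M)-1).
\end{equation}
In this class the coefficient of the index has been lowered to $3$ for $n=3$ in \cite{CG}, and to $7$ for $n=7$ in \cite{JL}. These proofs use the expansion of the ends as graphs over hyperplanes. When $n\geq7$ no such expansion exists in general, even for stable $M$.

Let $\cH(M)$ be the space of $L^2$ harmonic one-forms, and $H^1_c(M)$ the first de Rham cohomology with compact supports. Our main result is the following.

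\medskip
\noindent{\bf Theorem 1.} {\em Let $n\geq3$ and let $M^n$ be any complete minimal hypersurface in $\R^{n+1}$, with $k$ ends. Then
\[
k-1\leq\dim H^1_c(M)\leq\dim\cH(M)\leq c(n)\,\Ind(M),
\]
with $c(n)=\binom{n+1}{2}+1$. If $M$ is two-sided, one may take
\[
c(n)=\begin{cases}
4,& n=3,\\
8,& 4\leq n\leq7,\\
\lfloor n/2\rfloor(\lfloor n/2\rfloor+1)+2,& n\geq8.
\end{cases}
\]}

In particular, the one-end theorem of \cite{CSZ} and the vanishing of $\cH(M)$ for stable $M$ (see \cite{P}) hold without orientability. For $M$ of finite total curvature one has $\dim H^1_c(M)=b_1(M)+k-1$. So even in the embedded case with finite total curvature, Theorem 1 lowers the known coefficient of the index for every $n\neq3,7$, asymptotically by a factor of two. In that case (\ref{JL}) remains better for small index. We do not claim that $c(n)$ is optimal. The catenoid suggests the inequality $k-1\leq\Ind(M)$, which we have not been able to prove or disprove.

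The proof starts from the method of Ros \cite{Ro} and Savo \cite{Sa}, also used in \cite{Li}, in which the components of $\nu\wedge\omega$ serve as variations. Here $\nu$ is the unit normal and $\omega$ is a harmonic form. We use the observation of Chodosh-Gianocca \cite{CG} that a constant four-form can reduce the number of components. The total second variation of these components is zero, so the difficulty lies with those $\omega$ for which they are all Jacobi fields. Earlier work classifies such $\omega$ using the principal curvatures or the asymptotics of the ends. Our new step is to contract $\nu\wedge\omega$ with the position vector. For precisely these troublesome forms, a Pohozaev identity shows that the resulting variations have total second variation $-(n-2)\int_M|\omega|^2$. A related formula for the dilation field, under finite total curvature, is \cite[Corollary 4.2]{CG}.

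Finally, we determine how far stability can be weakened in the one-end theorem. We call a minimal submanifold $\delta$-stable if
\begin{equation}\label{delta}
\delta\int_M|A|^2h^2\leq\int_M|\nabla h|^2
\end{equation}
for all compactly supported functions $h$, where $A$ is the second fundamental form. The catenoid has two ends and is $\frac{n-2}{n}$-stable, by Tam-Zhou \cite{TZ}.

\medskip
\noindent{\bf Theorem 2.} {\em Let $n\geq4$ and $\delta\geq\frac{n-2}{n}$, and let $M^n$ be a complete minimal submanifold of a Euclidean space, of any codimension.

(1) If $M$ is $\delta$-stable, then either $H^1_c(M)=0$ and $M$ has one end, or $\delta=\frac{n-2}{n}$ and $M$ is a catenoid in an affine $(n+1)$-space.

(2) If (\ref{delta}) holds for all $h$ supported outside some compact set, then $H^1_c(M)$ is finite dimensional and $M$ has finitely many ends.}

\medskip
For two-sided hypersurfaces, Cheng-Zhou \cite{CZ} proved the alternative between one end and the catenoid under the assumption $\sup_{B(R)}|A|=o(R^{(n-3)/2})$, with $o(\log R)$ when $n=3$. They asked whether it can be removed (see \cite[\S1]{CMMR}). Catino-Mari-Mastrolia-Roncoroni \cite{CMMR} removed it for $n=3$, a dimension which our proof does not cover. They noted that in general not even finiteness of the number of ends was known for $\delta$ near $\frac{n-2}{n}$; see \cite{Ra} for $\delta>(\frac{n-1}{n})^2$. Their theorem and Theorem 2 together answer the question for all $n\geq3$.

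\section{The Proof of Theorem 1}

We begin with notation and a lemma valid in any codimension. Let $x$ be the immersion of a complete minimal submanifold $M^n$, $n\geq3$. Fix a point $o\in M$ and translate so that $x(o)=0$. Let $\rho$ be the intrinsic distance from $o$ and $B(R)=\{\rho<R\}$, so that $|x|\leq\rho$. We use the Lipschitz cut-off functions
\[
\phi_R=\max\{0,\min\{1,2-\rho/R\}\}.
\]
One-forms are identified with tangent vector fields, and $y^T$ denotes the tangential part of a vector $y$. Thus $\cH(M)$ consists of the $L^2$ fields $\omega$ for which $\nabla\omega$ is symmetric and trace-free.

We will use the inequality
\begin{equation}\label{alg}
|S\tau|^2\leq\frac{n-1}{n}|S|^2
\end{equation}
for a trace-free symmetric $S$ and a unit vector $\tau$. Equality holds only if $S$ is a multiple of $\mathrm{Id}-n\,\tau\otimes\tau$. Both facts follow from $|S|^2\geq a^2+2|S\tau-a\tau|^2+a^2/(n-1)$, where $a=\la S\tau,\tau\ra$.

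Let $\mathcal D$ be the completion of $C_c^\infty(M)$ in the norm $\|\nabla h\|_{L^2}$. The following lemma is known (see Carron \cite{C1,C2}); we include the proof.

\medskip
\noindent{\bf Lemma 1.} {\em Every $h\in\mathcal D$ satisfies
\begin{equation}\label{hardy}
\int_M\frac{h^2}{1+|x|^2}\leq\frac{4}{(n-2)^2}\int_M|\nabla h|^2.
\end{equation}
For each closed compactly supported one-form $\alpha$ there is a smooth $v\in\mathcal D$ such that $\omega=\alpha-dv$ lies in $\cH(M)$ and is orthogonal to $d\mathcal D$. The map $[\alpha]\mapsto\omega$ is a linear injection of $H^1_c(M)$ into $\cH(M)$. Moreover $k-1\leq\dim H^1_c(M)$.}

\medskip
{\bf Proof}: By minimality $\dv x^T=n$, and so
\[
\dv\frac{x^T}{1+|x|^2}\geq\frac{n-2}{1+|x|^2}.
\]
Multiplying by $h^2$, integrating by parts and applying the Cauchy-Schwarz inequality gives (\ref{hardy}). In particular $\mathcal D\subset W^{1,2}_{loc}$. Let $dv$ be the $L^2$ projection of $\alpha$ onto $d\mathcal D$. Then $\omega$ is closed and coclosed, it depends only on $[\alpha]$, and $v$ is smooth by elliptic regularity.

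Suppose $\omega=0$. Then $v$ is constant on each of the finitely many components of the complement of a smooth compact domain containing the support of $\alpha$. An unbounded component $E$ contains intrinsic balls of arbitrarily large radius $R$ on which $\rho\leq3R$. Such a ball has at least the volume of a Euclidean $n$-ball of radius $R$ (see the proof of \cite[Lemma 1]{CSZ}). Hence $\int_E(1+|x|^2)^{-1}=\infty$, and (\ref{hardy}) forces $v=0$ on $E$. So $v$ has compact support and $[\alpha]=0$.

Finally, suppose the complement of a smooth compact domain has $s$ unbounded components. Choose smooth functions $\chi_1,\dots,\chi_s$ such that, outside a compact set, $\chi_j$ is $1$ on the $j$-th component and $0$ on the others. If $\sum a_jd\chi_j$ is zero in $H^1_c(M)$, then all $a_j$ are equal. Thus $s-1\leq\dim H^1_c(M)$. \qed

For the rest of this section $M$ is a hypersurface. Let $\nu$ be a local unit normal and $D$ the Euclidean derivative, with the conventions
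\[
D_Y\nu=AY,\qquad D_YY'=\nabla_YY'-\la AY,Y'\ra\nu .
\]
A {\em variation} is the coefficient $f$ of a normal field $f\nu$. If $M$ is one-sided, then $f$ is only locally defined and changes sign with $\nu$, as does $A$. Every integrand below is independent of the choice of $\nu$. Put
\[
L=\Delta+|A|^2,\qquad Q(f,g)=\int_M\big(\la\nabla f,\nabla g\ra-|A|^2fg\big),\qquad Q(f)=Q(f,f).
\]
For vector-valued variations, $L$ acts on each component and $Q$ is summed over the components. If $f$ is smooth and $\phi$ is Lipschitz with compact support, then
\begin{equation}\label{cut}
Q(\phi f)=\int_M|\nabla\phi|^2|f|^2-\int_M\phi^2\la f,Lf\ra .
\end{equation}

We fix a bilinear map $\times:\R^{n+1}\times\R^{n+1}\to\R^r$ satisfying
\begin{equation}\label{cross}
|a\times b|^2=|a|^2|b|^2-\la a,b\ra^2.
\end{equation}
Such maps are the admissible pairings of \cite{CG} in another notation. We need three examples.
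\begin{itemize}
\item[(i)] $a\times b=a\wedge b$, with $r=\binom{n+1}{2}$.
\item[(ii)] Regard $\R^{n+1}$ as a subspace of $\mathbb C^m$, where $m=\lfloor n/2\rfloor+1$, and let
\[
a\times b=\Big(\mathrm{Im}\sum_ja_j\bar b_j,\ (a_jb_l-a_lb_j)_{j<l}\Big).
\]
Here $r=m(m-1)+1$, and (\ref{cross}) is Lagrange's identity.
\item[(iii)] For $n\leq7$, regard $\R^{n+1}$ as a subspace of the octonions and let $a\times b=\mathrm{Im}(a\bar b)$, with $r=7$. For $n=7$ this is the pairing of \cite{JL}.
\end{itemize}
In each case of Theorem 1, $c(n)=r+1$ for one of these examples.

By (\ref{cross}), $\times$ is skew. Define $\Omega$ by
\begin{equation}\label{Omega}
\la a\times b,c\times d\ra=\la a,c\ra\la b,d\ra-\la a,d\ra\la b,c\ra+\Omega(a,b,c,d).
\end{equation}
Then $\Omega$ is skew in each pair, is symmetric under exchange of the pairs, and satisfies $\Omega(a,b,a,b)=0$. Polarizing in $b$ gives $\Omega(a,b,a,d)=0$, so $\Omega$ is alternating. In example (i), $\Omega=0$.

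For $\eta,\omega\in\cH(M)$ we define variations $X_\omega$ and $Z_\omega$, with values in $\R^r$ and $\R^{n+1}$, by
\[
X_\omega=\nu\times\omega,\qquad \la Z_\omega,c\ra=\la x\times c,X_\omega\ra\quad(c\in\R^{n+1}).
\]
Note that $|X_\omega|=|\omega|$ and $|Z_\omega|\leq|x||\omega|$. We also define a symmetric tensor $T_{\eta,\omega}$ and a tangent field $W_{\eta,\omega}$ by
\[
T_{\eta,\omega}=\eta\otimes\omega+\omega\otimes\eta-\la\eta,\omega\ra\mathrm{Id},\qquad
\la W_{\eta,\omega},Y\ra=\Omega(\nu,\eta,A\omega,Y).
\]
Fix a unit vector $e\in\R^{n+1}$.

\medskip
\noindent{\bf Lemma 2.} {\em For all $\eta,\omega\in\cH(M)$,
\begin{equation}\label{XLX}
\la X_\eta,LX_\omega\ra=2\,\dv W_{\eta,\omega}.
\end{equation}
If $LX_\omega=0$, then
\begin{align}
\la Z_\omega,LZ_\omega\ra&=(n-2)|\omega|^2+\dv\big(T_{\omega,\omega}x^T+|x|^2W_{\omega,\omega}\big),\label{ZLZ}\\
\la X_\eta,L(e\times Z_\omega)\ra&=\dv\big(T_{\eta,\omega}e^T+2\la x,e\ra W_{\eta,\omega}\big).\label{XLZ}
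\end{align}}

Identity (\ref{XLX}) is a polarized form of \cite[Lemma 7.1]{CG}.

\medskip
{\bf Proof}: We compute at the center of a geodesic orthonormal frame $\{e_i\}$ and sum over repeated indices. We will often use that $Se_i\wedge e_i=0$ when $S$ is symmetric.

The Codazzi equation gives $\dv A=0$. The Bochner and Gauss formulas give $\nabla_i\nabla_i\omega=-A^2\omega$. Viewing $\nu$ and $\omega$ as $\R^{n+1}$-valued functions, we therefore have
\[
\Delta\nu=-|A|^2\nu,\qquad D_i\omega=\nabla_i\omega-\la Ae_i,\omega\ra\nu,\qquad
\Delta\omega=-2A^2\omega-2\la A,\nabla\omega\ra\nu .
\]
It follows that $D_iX_\omega=Ae_i\times\omega+\nu\times\nabla_i\omega$ and
\[
LX_\omega=2Ae_i\times\nabla_i\omega-2A^2\omega\times\nu-2\nu\times A^2\omega=2Ae_i\times\nabla_i\omega .
\]
By (\ref{Omega}), $\la X_\eta,LX_\omega\ra=2\Omega(\nu,\eta,Ae_i,\nabla_i\omega)$.

Now differentiate $\Omega(\nu,\eta,A\omega,e_i)$ along $e_i$. The normal parts of the derivatives of the last three entries contribute nothing, because $\nu$ is already an entry. The terms containing $Ae_i$, $\nabla_i\eta$ and $(\nabla_iA)\omega=(\nabla_\omega A)e_i$ vanish by symmetry. Hence
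\[
\dv W_{\eta,\omega}=\Omega(\nu,\eta,A\nabla_i\omega,e_i).
\]
Since $A$ and $\nabla\omega$ are symmetric, $A\nabla_i\omega\wedge e_i=Ae_i\wedge\nabla_i\omega$. This proves (\ref{XLX}).

Suppose now that $LX_\omega=0$. Then $\dv W_{\eta,\omega}=0$ for every $\eta$, by (\ref{XLX}). Since $\Delta x=0$,
\[
L\la Z_\omega,c\ra=2\la e_i\times c,\ Ae_i\times\omega+\nu\times\nabla_i\omega\ra .
\]
Expand the right side by (\ref{Omega}). The $\Omega$ terms vanish by symmetry, and $\mathrm{tr}A=\dv\omega=0$. What remains is $-2\la c,A\omega\ra$, so
\[
LZ_\omega=-2A\omega .
\]
Using (\ref{Omega}) again, we obtain
\begin{align*}
\la Z_\omega,LZ_\omega\ra&=-2\la x\times A\omega,\nu\times\omega\ra
=-2\la x,\nu\ra\la A\omega,\omega\ra+2\la W_{\omega,\omega},x^T\ra,\\
\la X_\eta,L(e\times Z_\omega)\ra&=-2\la\nu\times\eta,e\times A\omega\ra
=-2\la e,\nu\ra\la A\omega,\eta\ra+2\la W_{\eta,\omega},e^T\ra .
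\end{align*}
Because the fields $W$ are divergence-free, the last terms equal $\dv(|x|^2W_{\omega,\omega})$ and $2\,\dv(\la x,e\ra W_{\eta,\omega})$, respectively.

The tensor $T_{\eta,\omega}$ is divergence-free, since $\eta$ and $\omega$ are closed and coclosed. Also $\nabla x^T=\mathrm{Id}-\la x,\nu\ra A$ and $\nabla e^T=-\la e,\nu\ra A$. Thus
\begin{align*}
\dv(T_{\omega,\omega}x^T)&=(2-n)|\omega|^2-2\la x,\nu\ra\la A\omega,\omega\ra,\\
\dv(T_{\eta,\omega}e^T)&=-2\la e,\nu\ra\la A\omega,\eta\ra .
\end{align*}
Substitution gives (\ref{ZLZ}) and (\ref{XLZ}). \qed

\noindent{\bf Lemma 3.} {\em Suppose either that $\Omega=0$, or that $M$ is two-sided and stable outside a compact set. Let $\eta,\omega\in\cH(M)$ with $LX_\omega=0$. Then, as $R\to\infty$,
\[
Q(\phi_RX_\eta)\to0,\qquad Q(\phi_RX_\eta,\ \phi_{3R}\,e\times Z_\omega)\to0,
\]
\[
Q(\phi_RZ_\omega)\to-(n-2)\int_M|\omega|^2 .
\]}

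{\bf Proof}: Let $U_R=B(2R)\setminus B(R)$. We first claim that for all $\xi,\zeta\in\cH(M)$,
\begin{equation}\label{err}
\int_{U_R}\big(|\xi||\zeta|+R\,|W_{\xi,\zeta}|\big)\to0 .
\end{equation}
The first term tends to zero because $\xi,\zeta\in L^2$. If $\Omega=0$, then $W_{\xi,\zeta}=0$ and we are done.

Otherwise, take a Lipschitz function $\psi$ equal to $1$ on $U_R$, vanishing on $B(R/2)$ and outside $B(3R)$, with $|\nabla\psi|\leq2/R$. For large $R$ we may apply stability to $\psi|\zeta|$. With the Kato inequality and the Bochner formula this gives
\[
\int_M\psi^2|A|^2|\zeta|^2\leq\int_M|\nabla(\psi\zeta)|^2
=\int_M|\nabla\psi|^2|\zeta|^2+\int_M\psi^2|A\zeta|^2 .
\]
By (\ref{alg}) the last term can be absorbed, and so
\[
R^2\int_{U_R}|A|^2|\zeta|^2\leq4n\int_{M\setminus B(R/2)}|\zeta|^2\to0 .
\]
Since $|W_{\xi,\zeta}|\leq C|\xi||A||\zeta|$, the Cauchy-Schwarz inequality proves (\ref{err}).

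Let $V$ be any of the vector fields whose divergence appears in Lemma 2, taking both forms equal to $\eta$ in (\ref{XLX}). For $R\geq1$ we have $|V|\leq CR(|\xi||\zeta|+R|W_{\xi,\zeta}|)$ on $U_R$, for suitable $\xi,\zeta\in\{\eta,\omega\}$. Integration by parts and (\ref{err}) show that
\[
\int_M\phi_R\,\dv V\to0,\qquad\int_M\phi_R^2\,\dv V\to0 .
\]
Moreover
\[
\int_M|\nabla\phi_R|^2(|X_\eta|^2+|Z_\omega|^2)\leq\int_{U_R}(R^{-2}|\eta|^2+4|\omega|^2)\to0 .
\]
The first and third limits now follow from (\ref{cut}), (\ref{XLX}) and (\ref{ZLZ}). Since $\phi_{3R}=1$ near the support of $\phi_R$, the second expression equals $-\int_M\phi_R\la X_\eta,L(e\times Z_\omega)\ra$. It tends to zero by (\ref{XLZ}). \qed

We can now prove Theorem 1. By Lemma 1, it suffices to show that $\dim\cH(M)\leq(r+1)I$ when $I=\Ind(M)$ is finite. We use example (i) in general, and any of the three examples when $M$ is two-sided.

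Choose an $I$-dimensional space $\mathcal N$ of smooth compactly supported variations on which $Q$ is negative definite. By maximality and approximation, $Q\geq0$ on the space $\mathcal N^\perp$ of compactly supported Lipschitz variations that are $Q$-orthogonal to $\mathcal N$. In particular $M$ is stable outside a compact set, and Lemma 3 applies.

Suppose that $\cH(M)$ has a subspace $\mathcal V$ of dimension $(r+1)I+1$. Write $\mathcal V=\mathcal V_0\oplus\mathcal V_1$, where $\mathcal V_0=\{\omega\in\mathcal V:LX_\omega=0\}$. By (\ref{cross}), the linear map
\[
J:\R^{n+1}\to\R^{r+1},\qquad Jy=(e\times y,\la e,y\ra),
\]
is an isometric embedding. For $\omega\in\mathcal V_0$ and $\eta\in\mathcal V_1$ put $F=(X_\eta,0)+JZ_\omega$. The conditions
\begin{equation}\label{orth}
\int_MF\,Lg=0\qquad\mbox{for all }g\in\mathcal N
\end{equation}
are $(r+1)I$ linear equations for $(\omega,\eta)$. Hence they have a solution $(\omega,\eta)\neq(0,0)$.

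For this solution set $F_R=\phi_R(X_\eta,0)+\phi_{3R}JZ_\omega$. When $R$ is large, $F_R=F$ near the supports of the elements of $\mathcal N$. So each component of $F_R$ lies in $\mathcal N^\perp$, and
\[
0\leq Q(F_R)=Q(\phi_RX_\eta)+2Q(\phi_RX_\eta,\ \phi_{3R}\,e\times Z_\omega)+Q(\phi_{3R}Z_\omega).
\]
By Lemma 3 the right side tends to $-(n-2)\int_M|\omega|^2$. Since $n\geq3$, we conclude that $\omega=0$.

Now let $f$ be a component of $X_\eta$. For large $R$, all components of $\phi_RX_\eta$ lie in $\mathcal N^\perp$, so
\[
0\leq Q(\phi_Rf)\leq Q(\phi_RX_\eta)\to0.
\]
For smooth $g\in\mathcal N^\perp$ and large $R$, the Cauchy-Schwarz inequality on $\mathcal N^\perp$ gives
\[
\Big(\int_Mf\,Lg\Big)^2=Q(\phi_Rf,g)^2\leq Q(\phi_Rf)\,Q(g)\to0 .
\]
For $g\in\mathcal N$ the same integral vanishes by (\ref{orth}). Every smooth compactly supported variation is a sum of two variations of these kinds, so $Lf=0$. Therefore $\eta\in\mathcal V_0\cap\mathcal V_1=\{0\}$. This contradicts $(\omega,\eta)\neq(0,0)$, and Theorem 1 is proved. \qed

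\section{The Proof of Theorem 2}

In this section $n\geq4$ and the codimension is arbitrary. Let $\cH_c$ be the image of $H^1_c(M)$ under the injection of Lemma 1, and put
\[
\beta=\frac{n-2}{n-1},\qquad P=\frac{n-2}{n}|A|^2,\qquad Q_P(h)=\int_M\big(|\nabla h|^2-Ph^2\big).
\]
As in \cite{LW2} and \cite{CZ}, we work with the power $|\omega|^\beta$. The curvature assumption of \cite{CZ} is replaced by the next lemma. It combines (\ref{hardy}) with the truncation method familiar from elliptic equations with $L^1$ data \cite{BG}.

\medskip
\noindent{\bf Lemma 4.} {\em For each $\omega\in\cH_c$ there is a constant $C$ such that
\[
\int_{B(R)}|\omega|^{2\beta}\leq CR^{\frac{2}{n-1}}\qquad(R\geq1).
\]
In particular $\int_M|\nabla\phi_R|^2|\omega|^{2\beta}\to0$ as $R\to\infty$.}

\medskip
{\bf Proof}: Write $\omega=\alpha-dv$ as in Lemma 1. Since $\alpha$ has compact support, it is enough to estimate $\nabla v$. For $t>0$ the function $v_t=\max\{-t,\min\{v,t\}\}$ belongs to $\mathcal D$, so $\omega$ is orthogonal to $dv_t$. Hence
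\[
\int_M|\nabla v_t|^2=\int_M\la\alpha,\nabla v_t\ra=-\int_Mv_t\,\dv\alpha\leq Ct .
\]
By (\ref{hardy}) it follows that $\int_{B(R)}v_t^2\leq CR^2t$.

Let $G_0=\{|v|>1/2\}$, and let $G_j=\{2^{-j-1}<|v|\leq2^{-j}\}$ for $j\geq1$. Take $t=2^{-j}$ in the two estimates above; when $j=0$ use also $\nabla v\in L^2$. We get, with $C$ independent of $j$ and $R$,
\[
\int_{G_j}|\nabla v|^2\leq C2^{-j},\qquad\vol(G_j\cap B(R))\leq CR^22^j .
\]
H\"older's inequality gives
\[
\int_{G_j\cap B(R)}|\nabla v|^{2\beta}\leq(C2^{-j})^{\frac{n-2}{n-1}}(CR^22^j)^{\frac1{n-1}}
=CR^{\frac2{n-1}}\,2^{-j\frac{n-3}{n-1}} .
\]
This is summable in $j$ because $n\geq4$. Since $\nabla v=0$ almost everywhere on $\{v=0\}$, the lemma follows. \qed

\noindent{\bf Lemma 5.} {\em Let $\omega\in\cH(M)$ and $f=|\omega|^\beta$. On the open set $\{\omega\neq0\}$ we have $\mu:=\Delta f+Pf\geq0$. At a point where $\mu=0$, every shape operator is a multiple of $\mathrm{Id}-n\,\tau\otimes\tau$, with $\tau=\omega/|\omega|$. For $\epsilon>0$, $f_\epsilon=\max\{f-\epsilon,0\}$ and any compactly supported Lipschitz function $\psi$,
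\begin{equation}\label{cacc}
Q_P(\psi f_\epsilon)+\int_{\{\omega\neq0\}}\psi^2f_\epsilon\,\mu\leq\int_M|\nabla\psi|^2f^2+\epsilon\int_MP\psi^2f .
\end{equation}}

{\bf Proof}: Let $A_1,A_2,\dots$ be the shape operators for an orthonormal normal frame. By the Bochner and Gauss formulas,
\[
\Delta f=\beta|\omega|^{\beta-2}\Big(|\nabla\omega|^2-\frac{n}{n-1}\big|\nabla|\omega|\big|^2-\sum_s|A_s\omega|^2\Big).
\]
Since $\nabla|\omega|=\nabla_\tau\omega$, we may apply (\ref{alg}) to $\nabla\omega$ and to each $A_s$. This gives $\Delta f\geq-Pf$, together with the statement about equality.

The function $\psi^2f_\epsilon$ is Lipschitz with compact support in $\{\omega\neq0\}$, where $f$ is smooth. Thus
\[
\int_M|\nabla(\psi f_\epsilon)|^2=\int_M|\nabla\psi|^2f_\epsilon^2-\int_{\{\omega\neq0\}}\psi^2f_\epsilon\Delta f .
\]
Substituting $\Delta f=\mu-Pf$ and using $f_\epsilon(f-f_\epsilon)\leq\epsilon f$, we obtain (\ref{cacc}). \qed

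\noindent{\bf Lemma 6.} {\em Suppose that on a non-empty open set $U\subset M$ there is a smooth unit field $\tau$ such that every shape operator is a multiple of $\mathrm{Id}-n\,\tau\otimes\tau$. Then $M$ is an affine $n$-plane, or a catenoid in an affine $(n+1)$-space.}

\medskip
{\bf Proof}: Recall that minimal submanifolds are real analytic. If $A=0$ on $U$, then $M$ is therefore a plane. Otherwise, after shrinking $U$, we may assume that $U$ is connected and that the second fundamental form on $U$ is $\sigma\zeta$. Here $\zeta$ is a unit normal field and $\sigma$ is a non-degenerate symmetric form.

The component of the Codazzi equation orthogonal to $\zeta$ reads
\[
\sigma(Y_2,Y_3)\nabla^\perp_{Y_1}\zeta=\sigma(Y_1,Y_3)\nabla^\perp_{Y_2}\zeta .
\]
Given $Y_1$, choose $Y_2,Y_3$ with $\sigma(Y_1,Y_3)=0\neq\sigma(Y_2,Y_3)$. This shows that $\nabla^\perp\zeta=0$. Hence $TM\oplus\R\zeta$ is constant along $U$, and $U$ is a hypersurface in an affine $(n+1)$-space. Its principal curvatures are $\lambda\neq0$, with multiplicity $n-1$, and $-(n-1)\lambda$.

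By do Carmo-Dajczer \cite[Theorem 4.2]{DD}, a hypersurface of dimension at least three with such principal curvatures is locally a rotation hypersurface. Being minimal and non-flat, it is a piece of a catenoid $\mathcal C$. As $\mathcal C$ is a closed analytic submanifold, analytic continuation shows that $x(M)\subset\mathcal C$. Since $M$ is complete, $x:M\to\mathcal C$ is a covering. It is an isometry because $\mathcal C\cong\R\times S^{n-1}$ is simply connected. \qed

We now prove part (1) of Theorem 2. If $H^1_c(M)=0$, then $M$ has one end by Lemma 1. Otherwise choose $0\neq\omega\in\cH_c$. By (\ref{delta}),
\[
Q_P(\psi f_\epsilon)\geq\Big(\delta-\frac{n-2}{n}\Big)\int_M|A|^2\psi^2f_\epsilon^2 .
\]
In (\ref{cacc}) take $\psi=\phi_R$, let $\epsilon\to0$, and then let $R\to\infty$. Lemma 4 yields
\[
\Big(\delta-\frac{n-2}{n}\Big)\int_M|A|^2f^2+\int_{\{\omega\neq0\}}f\mu=0 .
\]
Both terms are non-negative, so $\mu=0$ on $\{\omega\neq0\}$. By Lemmas 5 and 6, $M$ is a plane or a catenoid. A plane has $H^1_c=0$, so $M$ is a catenoid. Its second fundamental form vanishes nowhere, and hence $\delta=\frac{n-2}{n}$.

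For part (2), suppose that $Q_P\geq0$ outside a compact set $K\subset B(R_0)$. On any domain where $Q_P\geq0$ there is a positive solution of $\Delta w+Pw=0$ (see \cite{FS} or \cite[Lemma 3.10]{PRS}). Choose one on each component of $M\setminus K$. For a compactly supported Lipschitz function $h$ vanishing on $B(R_0)$, integration by parts gives
\[
Q_P(h)=\int_{M\setminus K}w^2|\nabla(h/w)|^2 .
\]
Fix a bounded connected smooth domain $U\supset B(R_0+2)$. On $\overline U\setminus B(R_0)$ the function $w$ lies between two positive constants. The Poincar\'e inequality on $U$, for functions vanishing on $B(R_0)$, therefore gives $\int_Uh^2\leq C\,Q_P(h)$.

Let $\chi$ be a fixed cut-off function equal to $0$ on $B(R_0)$ and to $1$ outside $B(R_0+1)$. Given $\omega\in\cH_c$, take $h=\chi\phi_Rf_\epsilon$ and use (\ref{cacc}). Letting $\epsilon\to0$ and then $R\to\infty$, we get from Lemma 4 that $\int_U\chi^2f^2\leq C\int_M|\nabla\chi|^2f^2$. Consequently
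\[
\int_U|\omega|^{2\beta}\leq C\int_{B(R_0+1)}|\omega|^{2\beta},
\]
with $C$ independent of $\omega\in\cH_c$. Since $2\beta>1$ and harmonic forms on $M$ are analytic, the $L^{2\beta}(B(R_0+1))$ norm is a norm on $\cH_c$. By the last inequality and interior elliptic estimates, its unit ball is precompact. So $\cH_c$ is finite dimensional, and Lemma 1 completes the proof of Theorem 2. \qed

\end{document}
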